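\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Fact}{Fact}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\bu}{\bullet}
\newcommand{\Gc}{{\check G}}
\newcommand{\Bc}{{\check B}}
\newcommand{\Tc}{{\check T}}
\newcommand{\Uc}{{\check U}}
\newcommand{\Pc}{{\check P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ut}{{\widetilde{\mathcal U}}}
\newcommand{\fW}{{}^f W}
\newcommand{\mon}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
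\newcommand{\dpsi}{\delta_\psi}
\newcommand{\sR}{\mathsf R}
\newcommand{\hh}{\mathsf{hom}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}

\title[Cells and unipotent centralizers in every characteristic]
{Cells in affine Weyl groups and unipotent centralizers in every
characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simple perverse sheaves on the affine flag variety, with coefficients in a
field $k$ of characteristic $\ell$, divide the affine Weyl group into cells.
We prove that for every $\ell$, bad primes included, the two-sided cells
correspond to the unipotent classes of the dual group over $k$, and that
truncated convolution recovers the tensor category of representations of the
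scheme-theoretic centralizer. This extends the theorems of Lusztig and
Bezrukavnikov from characteristic zero. The main tool is a form of the
Arkhipov--Bezrukavnikov equivalence, which we establish without restriction
on $\ell$.
\end{abstract}
\maketitle

\section{Introduction}

Fix an adjoint simple group $G$. Write $W$ for its extended affine Weyl group,
$W_f$ for the finite Weyl group, and $W^f$ for the set of shortest elements in
the double cosets of $W_f$. A coefficient field $k$ determines simple perverse
sheaves $L_w$, $w\in W$, on the affine flag variety, and a dual group $\Gc$
over $k$. By recording which $L_x$ occur in convolutions with $L_y$ one
divides $W$ into left, right and two-sided cells.

In characteristic zero these are the Kazhdan--Lusztig cells. Lusztig
\cite{L1} matched two-sided cells $c$ with classes of unipotent elements
$u\in\Gc$, and conjectured in \cite{L2} a description of the truncated
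convolution on $c$ in terms of the centralizer $Z_u$. Bezrukavnikov \cite{B1}
attached a monoidal category $\cA_d$ to each Duflo involution $d\in c$. He
proved that $\cA_d\cong\Rep(H_d)$ for a subgroup $H_d\subset Z_u$, and that
$H_d$ contains a maximal reductive subgroup of $Z_u$ when $d\in W^f$. The
equality $H_d=Z_u$ for this $d$, and the comparison of the orders on cells and
on classes, came in \cite{B2}. The rest of the cell is treated in
\cite{BO,BL}.

Less is known when $k$ has characteristic $\ell>0$. Bezrukavnikov, Riche and
Rider \cite{BRR} settled the cell of the identity, which corresponds to the
regular class, under restrictions on $\ell$. These exclude all bad primes, and
require for instance $\ell>31$ in type $E_8$. For $\ell$ larger than the
Coxeter number (and $\ell\ne19,31$ in types $E_7$, $E_8$), Bezrukavnikov and
Riche \cite{BR} described the affine Hecke category and its perverse
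$t$-structure by coherent sheaves. In that range much of what follows could
presumably be extracted from their work. The coherent side alone is understood
in good characteristic \cite{Ac,AHR}. Recently Taylor \cite{Ta} proved one
ingredient of \cite{AB,BRR}, the tilting property of averaged central sheaves,
over the integers; we will not need it.

This note treats all cells and all $\ell$. We show that the poset of two-sided
cells is the poset of unipotent classes of $\Gc$ (Theorem \ref{cells}). Every
left cell contains a distinguished involution $d$, and $\cA_d\cong\Rep(H_d)$
for a subgroup scheme $H_d\subset Z_u$ with $Z_u/H_d$ finite (Theorem
\ref{main}). For $d\in W^f$ the group $H_d$ is the whole scheme-theoretic
centralizer, reduced or not (Theorem \ref{canonical}). At bad primes the
answer differs from the classical one. For example, in type $E_8$ with
$\ell=2$ there are $74$ two-sided cells instead of $70$. These cells should
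not be confused with $p$-cells, which are defined by parity sheaves.

The proof in \cite{B1} uses weights and Lusztig's theorems on the asymptotic
Hecke algebra. Neither is available here, so the $a$-function and the Duflo
involutions have to be constructed. We first identify Iwahori--Whittaker
sheaves with coherent sheaves on the multiplicative Springer resolution, by
reducing full faithfulness to a computation in rank one. The unit for
truncated convolution then comes from the Koszul complex of the closure of a
unipotent class. Finally we realize truncated convolution as a tensor product
of bimodules over a finite dimensional algebra.

Several ideas are borrowed. The functor in \S\ref{functor} is that of
\cite{AB}, in a multiplicative form (compare \cite{DT} in characteristic
zero). Lemma \ref{rankone} plays the role of the regularity of monodromy in
\cite[\S6]{BRR}. The induction on weights in Proposition \ref{equiv} is
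modelled on \cite{B3}, and the passage to perverse coherent sheaves on
\cite{B2}. Lemma \ref{meets} extends a theorem of \cite{LX}, by a shifting
argument of the kind applied to Whittaker-degenerate objects in \cite{FR}.
Positive braids are used as in \cite{BM}. The algebra of \S\ref{algebra} is an
analogue of a fiber of the noncommutative Springer resolution of \cite{BM},
whose bimodules are related to cells in \cite{BL}.

\section{Preliminaries on tensor categories and algebras}

The field $k$ is algebraically closed, and group schemes are affine and of
finite type over $k$. By $\Rep$ we mean finite dimensional representations.

\begin{Lem}\label{tannaka}
Let $H\subset G'$ be group schemes, and let $\cA$ be a $k$-linear abelian
monoidal category with biexact product. Let
$\Rep(G')\to\cA\to\Rep(H)$ be exact monoidal functors whose composition is
restriction. Suppose that the second functor is faithful, and that every
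object of $\cA$ is a subquotient of one coming from $\Rep(G')$. Then
$\cA\cong\Rep(H')$ for a subgroup scheme $H\subset H'\subset G'$, in such a
way that both functors become restrictions.
\end{Lem}

\begin{proof}
By \cite[\S2]{DM}, $\cA$ is the category of comodules over a bialgebra $B$,
and the functors come from homomorphisms $\cO(G')\to B\to\cO(H)$. Comodules
over the image of $\cO(G')$ are closed under subquotients, so this image is
$B$. Thus $\Spec B$ is a closed submonoid of $G'$ containing $H$. It is a
subgroup scheme by \cite[Lemma 3]{B1}.
\end{proof}

\begin{Lem}\label{azumaya}
Let a group scheme $Z$ act on a finite dimensional algebra $A$. Let $N$ be a
simple object in the category of $Z$-equivariant right $A$-modules, and let
$\bar A$ be the quotient of $A$ by the annihilator of $N$.

a) The only $Z$-stable two-sided ideals of $\bar A$ are $0$ and $\bar A$.
Every finite dimensional equivariant $\bar A$-module is a subquotient of
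$U\otimes N$ for some $U\in\Rep(Z)$.

b) $\bar A$ is an Azumaya algebra over its center $C$, and $\Spec C\cong Z/H$
for a subgroup scheme $H$. The monoidal category of finite dimensional
equivariant $\bar A$-bimodules on which the two actions of $C$ agree is
equivalent to $\Rep(H)$, and $U\otimes\bar A$ corresponds to $U|_H$.
\end{Lem}

\begin{proof}
Choose a maximal ideal $\mathfrak n\subset\bar A$ with $N\mathfrak n\ne N$,
and write $\bar A/\mathfrak n={\rm Mat}_n(k)$. A nonzero stable ideal
$\mathfrak b$ satisfies $N\mathfrak b=N$, so it is not contained in
$\mathfrak n$. Hence the coaction gives an embedding
$\bar A\hookrightarrow\cO(Z)\otimes{\rm Mat}_n(k)$. The intersection of the
$Z(k)$-conjugates of $\mathfrak n$ goes to matrices with nilpotent entries, so
it is a nilpotent ideal. Therefore every maximal ideal is conjugate to
$\mathfrak n$, and a proper stable ideal is zero. The rest of (a) holds
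because $\bar A\subset N^*\otimes N$, and every equivariant module is a
quotient of some $U\otimes\bar A$.

We have seen that $\bar A$ satisfies the polynomial identities of $n\times n$
matrices and that all its simple modules have dimension $n$. By Artin's
theorem \cite{Art}, an algebra with these two properties is Azumaya over its
center. So the ideals of $C$ correspond to those of $\bar A$, and $C$ has no
proper nonzero stable ideal. The orbit of a $k$-point of the finite scheme
$\Spec C$ is a closed stable subscheme, hence equals $\Spec C$. Finally,
$\bar A\otimes_C-$ identifies $\Coh^Z(Z/H)=\Rep(H)$ with the bimodules in
question.
\end{proof}

\section{Notations and recollections}

\subsection{General notations}
The group $G$ is defined over an algebraically closed field of characteristic
$p>0$. We use \'etale sheaves with coefficients in
$k=\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$, where $\ell$ is
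any prime other than $p$. The dual group $\Gc$ is simply connected. Let
$\Bc=\Tc\Uc$ be its Borel subgroup with negative roots, and $\Lambda$ its
weight lattice. For dominant $\lambda$ put
$V_\lambda={\rm Ind}_{\Bc}^{\Gc}k_\lambda$.

We have $W=W_f\ltimes\Lambda$. Translations are written $t_\lambda$, and the
length of $w$ is $|w|$. The Iwahori subgroup $I$ is chosen so that the
fundamental alcove is dominant. Then the set $\fW$ of shortest elements of the
cosets $W_fw$ corresponds to the dominant alcoves, and
$W^f=\fW\cap(\fW)^{-1}$. The letter $s$ denotes a simple reflection. It is
called finite if it lies in $W_f$.

Let $D$ be the $I$-equivariant bounded derived category of the affine flag
variety, with convolution $*$ and unit $\delta$, and let $\cP\subset D$ be the
category of perverse sheaves. It contains the standard, costandard and simple
objects $\Delta_w$, $\nabla_w$, $L_w$. We write $H^i$ for perverse cohomology.
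A \emph{constituent} of a complex is a composition factor of one of its $H^i$.

The next three Facts hold for every $\ell$. We refer to \cite{AR} and
\cite[\S\S4, 7]{BRR}; the constructions are due to \cite{Ga,AB}.

\begin{Fact}\label{conv}
a) We have $\nabla_x*\nabla_y\cong\nabla_{xy}$ if $|xy|=|x|+|y|$, and
$\nabla_w$ is invertible with inverse $\Delta_{w^{-1}}$. Convolution with
$\nabla_w$ on either side is right $t$-exact, and with $\Delta_w$ left
$t$-exact. In $K(D)=\mathbb Z[W]$ we have $[\Delta_w]=[\nabla_w]=w$. The
objects $\Delta_w[n]$, $n\ge0$, generate $D^{\le0}$ under extensions.

b) There are exact sequences $0\to L_s\to\nabla_s\to\delta\to0$ and
$0\to\delta\to\Delta_s\to L_s\to0$. If $ws>w$, then $L_w*L_s$ is perverse. If
$ws<w$, then $L_w*\nabla_s\cong L_w[1]$, and $xs<x$ for every constituent
$L_x$ of $X*L_w$, $X\in D$.

c) Verdier duality $\mathbb D$ commutes with convolution and fixes each $L_w$.
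Inversion in the loop group induces a $t$-exact equivalence $\iota$ which
reverses convolution and sends $L_w$ to $L_{w^{-1}}$. The object
$X^\vee=\mathbb D\iota X$ is a left and right dual of $X$.
\end{Fact}

Using $\iota$ we will freely exchange left and right.

\subsection{Central sheaves}

\begin{Fact}\label{central}
a) There is a central functor $\cZ:\Rep(\Gc)\to D$, in the sense of
\cite[Definition 1]{B1}, with values in $\cP$. It is exact, and convolution
with $\cZ(V)$ is $t$-exact.

b) $\cZ$ has a unipotent monoidal automorphism $\mon$, compatible with the
isomorphisms $\cZ(V)*X\cong X*\cZ(V)$. Every object of $\cP$ carries a
functorial monodromy automorphism for loop rotation, which is trivial only if
the object is equivariant for loop rotation. Suitably normalized, it equals
$\mon$ on $\cZ(V)$.

c) There is a monoidal functor $\lambda\mapsto J_\lambda$ from $\Lambda$ to
$D$ with $J_\lambda=\nabla_{t_\lambda}$ for dominant $\lambda$. All
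$J_\lambda$ are perverse, and $\Hom^\bu(J_\lambda,J_\nu)=0$ unless
$\nu\le\lambda$. Let $\cW\subset\cP$ consist of their iterated extensions.
Objects $X\in\cW$ have a functorial finite filtration with subquotients
$\gr_\lambda(X)\otimes J_\lambda$, and $\gr:\cW\to\Rep(\Tc)$ is monoidal. The
functor $\cZ$ lands in $\cW$, and $\gr\circ\cZ$ is monoidally isomorphic to
restriction.
\end{Fact}

We write $V\otimes X$ for $X*\cZ(V)$. Define rational $\Gc$-modules
$R_\lambda$ by
\[
\Hom_{\Gc}(V,R_\lambda)=\Hom(\cZ(V),J_\lambda);
\]
this is possible because the right side is left exact in $V$. Convolution
makes $R=\bigoplus R_\lambda$ an algebra, and $R_0$ is central in it by Fact
\ref{central}(a). By rigidity
\begin{equation}\label{free}
\Hom(\cZ(V)*J_\lambda,\cZ(V')*J_\nu)=\Hom_{\Gc}(V,V'\otimes R_{\nu-\lambda}).
\end{equation}
Thus $\mon$ is a tensor automorphism of the functor $V\mapsto V\otimes R_0$.
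It amounts to a homomorphism $\cO(\Gc)\to R_0$, equivariant for conjugation.

In particular, a finite dimensional invariant subspace $V\subset\cO(\Gc)$
gives a morphism $\cZ(V)\to\delta$, and so a natural transformation
\[
\mu_V:V\otimes X\to X .
\]
Left convolution and $H^i$ commute with $V\otimes-$ and with $\mu$. So does
right convolution with a perverse sheaf, by Fact \ref{central}(b). For
equivariant coherent sheaves on a scheme over $\Gc$, we let $\mu_V$ be
multiplication by functions.

\subsection{Iwahori--Whittaker sheaves}
Let $D_{IW}$ be the Iwahori--Whittaker derived category, with heart
$\cP_{IW}$. It is a right module over $D$. Let $\dpsi$ be the clean object
attached to the identity, and put $\Av(X)=\dpsi*X$.

\begin{Fact}\label{IW}
The functor $\Av$ is $t$-exact. It kills $L_w$ for $w\notin\fW$, and the
$\Av L_w$, $w\in\fW$, are the distinct simple objects of $\cP_{IW}$. This is a
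highest weight category for the Bruhat order, with derived category $D_{IW}$.
Its standard and costandard objects are $\Av\Delta_w$ and $\Av\nabla_w$, and
they depend only on $W_fw$.
\end{Fact}

An object of $D_{IW}$ is \emph{degenerate} if it has no constituent $\Av L_w$
with $w\in W^f$. For finite $s$ we have
$(V\otimes\dpsi)*\nabla_s\cong V\otimes\dpsi$. If $ws<w$, the autoequivalence
$-*\nabla_s$ shifts $\Av L_w$, so $\Hom^i(V\otimes\dpsi,\Av L_w)$ is
independent of $i$ and hence zero. Thus
\begin{equation}\label{orth}
\Hom^\bu(V\otimes\dpsi,M)=0\quad\text{for degenerate }M .
\end{equation}

\subsection{The unipotent variety}
Let $\cU\subset\Gc$ be the unipotent variety, and let
$\pi:\Ut=\Gc\times^{\Bc}\Uc\to\cU$ be the Springer map. Put
$\cC=D^b\Coh^{\Gc}(\Ut)$. Functors on coherent complexes are derived, and
$\cH^i$ denotes their ordinary cohomology sheaves. The following holds in
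every characteristic; see \cite[Chapters 3, 4, 6]{Hu} and \cite{Sp} for (a),
and \cite{ArB} for (b).

\begin{Fact}\label{unip}
a) $\cU$ is a normal complete intersection, cut out by invariant functions,
and $\pi$ is an isomorphism over the regular class. There are finitely many
classes $O\subset\cU$, and the fibers of $\pi$ over $O$ have dimension
$a(O)=\frac12\operatorname{codim}O$.

b) There is a bounded $t$-structure on $D^b\Coh^{\Gc}(\cU)$, self-dual under
$R\cH om(-,\cO)$, for which $\cF$ lies in degrees $\le0$ if and only if
$\cH^i(\cF)$ vanishes along $O$ whenever $i>a(O)$. Objects of the heart,
called perverse coherent sheaves, have finite length. The simple ones are the
minimal extensions $IC(O,\rho)$, where $\rho$ is an irreducible representation
of the scheme-theoretic centralizer $Z_u$ of $u\in O$.
\end{Fact}

The dualizing sheaves of $\cU$ and $\Ut$ are equivariantly trivial. Hence
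$\pi_*\cO(\lambda)$ is dual to $\pi_*\cO(-\lambda)$, and both are perverse by
(a).

Put $\cU_O=\cU\setminus(\bar O\setminus O)$. For $\cF$ supported on $\bar O$,
the perverse cohomology $H^i(\cF)$ agrees on $\cU_O$ with
$\cH^{i+a(O)}(\cF)[-a(O)]$. Since $O$ is quasi-affine, vector bundles on it
are globally generated. So every representation of $Z_u$ is a quotient of a
representation of $\Gc$.

We fix a finite dimensional invariant subspace $V_O\subset\cO(\Gc)$ which
generates the ideal of $\bar O$. Let $\Kos_O$ be the Koszul complex
$\bigwedge^\bu V_O\otimes\cO_{\cU}$.

\subsection{Cells and Serre quotient categories}
Write $x\le_Ly$ if $L_x$ is a constituent of $X*L_y$ for some $X\in\cP$ or,
equivalently, for some $X\in D$. Define $\le_R$ and $\le_{LR}$ in the same way
from $L_y*X$ and $X*L_y*X'$. The equivalence classes of these preorders are
the left, right and two-sided \emph{cells}. By Fact \ref{conv}(b), the set
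$\{s:ws<w\}$ is constant on left cells, and $\{s:sw<w\}$ on right cells.
Two-sided cells are stable under inversion, since $L_w$ is a retract of
$L_w*L_w^\vee*L_w$.

For a two-sided cell $c$, let $D_{\le c}$ and $D_{<c}$ consist of the
complexes whose constituents lie in cells $\le c$, respectively $<c$. These
are two-sided ideals, with hearts $\cP_{\le c}$ and $\cP_{<c}$. The Verdier
quotient $D/D_{<c}$ is a rigid monoidal category, and it inherits a
$t$-structure with heart $\cP/\cP_{<c}$. Put $\cP_c=\cP_{\le c}/\cP_{<c}$. We
use the same subscripts for $D_{IW}$ and $\cP_{IW}$.

\section{Coherent sheaves}

\subsection{The functor $F$}\label{functor}
An equivariant vector bundle on $\Ut$ is a $\Bc$-equivariant projective module
over the positively graded ring $\cO(\Uc)$. A weight vector of least height
spans an equivariant line subbundle, so the bundle is an iterated extension of
the $\cO(\lambda)$. As $\Ut$ is smooth, $\cC$ is the bounded derived category
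of the exact category of such bundles. In particular the $\cO(\lambda)$
generate $\cC$.

\begin{Lem}\label{F}
There is a triangulated functor $F:\cC\to D$ which sends vector bundles to
$\cW$ and $\cO$ to $\delta$, with natural isomorphisms
\[
F(E(\lambda))\cong F(E)*J_\lambda,\qquad F(V\otimes E)\cong V\otimes F(E).
\]
The second one respects $\mu$, and takes the tautological automorphism of
$V\otimes\cO$ to $\mon$.
\end{Lem}

\begin{proof}
If all weights of $V$ are $\le\lambda$, then $\gr$ identifies
$\Hom(\cZ(V),J_\lambda)$ with $\Hom_{\Tc}(V,k_\lambda)$. For dominant
$\lambda$ let $b_\lambda:\cZ(V_\lambda)\to J_\lambda$ correspond to evaluation
at $1$. Applying $\gr$, we see that the $b_\lambda$ define an algebra
homomorphism $\cO(\Gc/\Uc)=\bigoplus V_\lambda\to R$. The automorphism
$\gr(\mon)$ is a unipotent element of $\Tc$, hence trivial, and so
$b_\lambda\circ\mon=b_\lambda$. It follows that the homomorphism
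$\cO(\Gc)\otimes\cO(\Gc/\Uc)\to R$ factors through the coordinate ring $S$ of
the affine scheme of finite type
\[
\{(g,x)\in\Gc\times\Spec\cO(\Gc/\Uc)\ :\ gx=x\}.
\]
The open part $x\in\Gc/\Uc$ of this scheme is a $\Tc$-torsor over $\Ut$.

By \eqref{free} we get a functor $V\otimes S(\lambda)\mapsto\cZ(V)*J_\lambda$
on finite sums of such equivariant graded $S$-modules, which we call free. It
has the stated compatibilities. Its composition with $\gr$ is the fiber at the
point $(1,\Uc)$.

A bounded above complex of free modules which is acyclic on the open part has
acyclic fiber at this point. Its image is then acyclic after applying $\gr$,
hence acyclic. Every finitely generated equivariant graded $S$-module is a
quotient of a free one, and $\Coh^{\Gc}(\Ut)$ is a Serre quotient of the
category of these modules. So $D^-\Coh^{\Gc}(\Ut)$ is the quotient of the
homotopy category of bounded above free complexes by the complexes just
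considered \cite[Theorem 3.2]{Mi}. We obtain
$F:D^-\Coh^{\Gc}(\Ut)\to D^-(\cP)$.

This functor sends $\cO(\lambda)$ to $J_\lambda$, so it restricts to an exact
functor from vector bundles to $\cW$. Convolution with $J_\lambda$ or $\cZ(V)$
preserves $\cW$ and has finite amplitude. It therefore preserves resolutions
within $\cW$, and the compatibilities pass from free modules to vector
bundles. Finally, the exact functor and these natural isomorphisms extend to
$\cC$ by the universal property of the bounded derived category of an exact
category \cite[\S7.4]{BCKW}, applied to the usual enhancement of $D$.
\end{proof}

We set $\Phi=\Av\circ F$.

\subsection{A computation in rank one}
Let $\alpha$ be a simple root of $\Gc$, with reflection $s$, fundamental
weight $\omega$ and minimal parabolic subgroup $\Pc\supset\Bc$. The
two-dimensional quotient ${\rm Ind}_{\Bc}^{\Pc}k_\omega$ of $V_\omega$ gives a
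quotient bundle $E_\alpha$ of $V_\omega\otimes\cO$, with an exact sequence
\[
0\to\cO(s\omega)\to E_\alpha\to\cO(\omega)\to0 .
\]
The tautological automorphism of $E_\alpha$ differs from the identity by a map
$\xi:\cO(\omega)\to\cO(s\omega)$. This map is the coordinate function of the
root $-\alpha$ on $\Uc$. Its zero scheme is a $\mathbb P^1$-bundle over
$\Gc\times^{\Pc}\Uc_{\Pc}$, where $\Uc_{\Pc}$ is the unipotent radical of
$\Pc$. The cokernel $Q_\alpha$ of $\xi$ is a line bundle on the zero scheme,
of degree $-1$ on the fibers. Hence
\begin{equation}\label{push}
\pi_*(U\otimes Q_\alpha)=0\quad\text{for }U\in\Rep(\Pc),
\end{equation}
where $U$ also denotes the associated bundle.

\begin{Lem}\label{rankone}
The object $\Phi(U\otimes Q_\alpha)$ is degenerate for every $U\in\Rep(\Pc)$.
\end{Lem}

\begin{proof}
Put $x=t_\omega s$. Then $xs\ne sx$, both have length $|x|+1$, and
$x^2=t_{2\omega-\alpha}$ is a dominant translation of length $2|x|$. So
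$J_\omega=\nabla_x*\nabla_s$ and $J_{s\omega}=\Delta_s*\nabla_x$. Let $\eta$
be the composition $\nabla_x*\nabla_s\to\nabla_x\to\Delta_s*\nabla_x$. The
fiber $\nabla_x*L_s$ of the first arrow lies in $D^{\le0}$, so this arrow is
onto. The second arrow is inverted by $\Av$. Thus $\Av(\eta)$ is nonzero and
surjective, with kernel $\Av(\nabla_x)*L_s$. We will show that $F(\xi)$ is a
nonzero multiple of $\eta$.

First we compute $\Hom^\bu(J_\omega,J_{s\omega})$ in the derived category
which is equivariant also for loop rotation. There $\Hom^\bu(\delta,\delta)$
is a polynomial ring $\Sigma$, generated in degree $2$ by the characters of
the maximal torus of $G$ and the rotation parameter $\hbar$. Let $C_s$ be the
cone of $\Delta_s\to\nabla_s$. By the Gysin sequence, $C_s[-1]$ is the cone of
$\pm\alpha^\vee:\delta[-2]\to\delta$. For reasons of support,
\[
\Hom^\bu(\Delta_s*\nabla_x,\nabla_x)=\Hom^\bu(\nabla_x,\nabla_{sx})=0,
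\qquad \Hom^\bu(\nabla_{sx},\nabla_{xs})=0 .
\]
The first vanishing gives
$\Hom^\bu(\nabla_{sx},\nabla_x)=\Hom^\bu(C_s*\nabla_x,\nabla_x)
=\Sigma/(\alpha^\vee)$. Here $\alpha^\vee\ne0$ in $\Sigma$ for every $\ell$,
because $\langle\omega,\alpha^\vee\rangle=1$. The second vanishing gives
\[
\Hom^\bu(J_\omega,J_{s\omega})=\Hom^\bu(\nabla_{sx},\nabla_x*\Delta_s)
=\Hom^\bu(\nabla_{sx},\nabla_x*C_s[-1]).
\]
The last group is computed by the cone of multiplication by
$x(\alpha^\vee)=-\alpha^\vee\pm\hbar$ on $\Sigma/(\alpha^\vee)$. So it equals
$\Sigma/(\alpha^\vee,\hbar)$. Degree $0$ shows that
$\Hom(J_\omega,J_{s\omega})=k\eta$. Degree $1$ shows that an extension of
$J_\omega$ by $J_{s\omega}$ splits if it is equivariant for loop rotation.

Suppose that $F(\xi)=0$. Then $\mon$ is trivial on the quotient $F(E_\alpha)$
of $\cZ(V_\omega)$. By Fact \ref{central}(b) this quotient is
$J_\omega\oplus J_{s\omega}$. Using $\Av(\eta)$ and the identity, we get
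$\dim\Hom(V_\omega\otimes\dpsi,\Av J_{s\omega})\ge2$. On the other hand
$\Av J_{s\omega}=\Av\nabla_x$, so convolution with $\nabla_s$ identifies this
space with $\Hom(V_\omega\otimes\dpsi,\Av\nabla_{t_\omega})$. Its dimension is
at most the multiplicity of the socle $\Av L_{t_\omega}$ in
$V_\omega\otimes\dpsi$, which is $1$ by Fact \ref{central}(c). This
contradiction proves that
\[
\Phi(Q_\alpha)\cong\Av(\nabla_x)*L_s[1].
\]

Let $\langle\nu,\alpha^\vee\rangle=0$. Then $J_\nu$ commutes with $\nabla_s$:
this follows from Fact \ref{conv}(a) for dominant $\nu$, and any such $\nu$ is
a difference of dominant ones. Hence $J_\nu$ commutes with $L_s$, the fiber of
the essentially unique nonzero map $\nabla_s\to\delta$. So does $\cZ(V)$. By
Fact \ref{conv}(b), the Lemma holds for $U=V\otimes k_\nu$, $V\in\Rep(\Gc)$.

Every $\Pc$-module is a quotient of one of these, by global generation on
$\Gc/\Pc$. Take an exact sequence $0\to U'\to U_2\to U_1\to U_0\to U\to0$ with
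$U_i$ of this form. Since $\Phi$ sends vector bundles to perverse sheaves,
$\Phi(U\otimes Q_\alpha)$ lies in degrees $-1,0$, and
$\Phi(U'\otimes Q_\alpha)[3]$ lies in degrees $\le-3$. So every constituent of
$\Phi(U\otimes Q_\alpha)$ occurs in some $\Phi(U_i\otimes Q_\alpha)$.
\end{proof}

\subsection{The equivalence}

\begin{Prop}\label{equiv}
The functor $\Phi:\cC\to D_{IW}$ is an equivalence.
\end{Prop}

\begin{proof}
Consider the triangulated subcategory of those $E$ for which
$\Hom^\bu(\cO,E)\to\Hom^\bu(\dpsi,\Phi E)$ is bijective. It contains every
$U\otimes Q_\alpha$, since both sides vanish by \eqref{push}, \eqref{orth} and
Lemma \ref{rankone}.

It contains $\cO(\lambda)$ for dominant $\lambda$. Indeed, the left side is
$H^\bu(\Bc,\cO(\Uc)\otimes k_\lambda)$. We have $H^\bu(\Bc,k)=k$, and
$H^\bu(\Bc,k_\nu)=0$ unless $\nu\le0$ \cite[II.4.10--4.11]{Ja}. The weights of
$\cO(\Uc)/k$ are $>0$. So the left side is $k$ for $\lambda=0$ and vanishes
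otherwise. The right side is $\Hom^\bu(\Av\Delta_1,\Av\nabla_{t_\lambda})$,
which is the same by Fact \ref{IW}.

Now let $\langle\lambda,\alpha^\vee\rangle=-n<0$. Let $U$ be a $\Pc$-module
with weights $\lambda-s\omega+i\alpha$, $0\le i<n$, each of multiplicity one.
In the exact sequence
\[
0\to U\otimes\cO(\omega)\to U\otimes\cO(s\omega)\to U\otimes Q_\alpha\to0
\]
the two bundles are filtered by the $\cO(\lambda+i\alpha)$, with $1\le i\le n$
and $0\le i<n$ respectively. So $\cO(\lambda)$ lies in our subcategory if the
$\cO(\lambda+i\alpha)$, $1\le i\le n$, do. These weights are higher than
$\lambda$ and lie in the convex hull of $W_f\lambda$. By descending induction
the subcategory contains all line bundles, and so it equals $\cC$.

Twisting by $\lambda$, we find that $\Phi$ is bijective on
$\Hom^\bu(\cO(\lambda),E)$. Hence $\Phi$ is fully faithful. The perverse sheaf
$\Av J_\lambda$ has the same class as $\Av\Delta_{t_\lambda}$, hence the same
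composition factors. By induction on length, every simple object lies in the
image of $\Phi$.
\end{proof}

\subsection{Perverse coherent sheaves}
Put $\Pi=\pi_*\Phi^{-1}$. Since $\cU$ is affine, $\Pi M=0$ if and only if
$\Hom^\bu(V\otimes\dpsi,M)=0$ for all $V$. So $\Pi$ kills degenerate objects,
and for finite $s$ we have
\begin{equation}\label{inv}
\Pi(M*\nabla_s)\cong\Pi M\cong\Pi(M*\Delta_s).
\end{equation}

\begin{Prop}\label{pcoh}
a) The functor $\Pi$ is $t$-exact.

b) We have $\pi_*\cO_{\Ut}=\cO_{\cU}$.

c) The map $w\mapsto\Pi\Av L_w$ is a bijection from $W^f$ to the set of simple
perverse coherent sheaves.
\end{Prop}

\begin{proof}
a) By \eqref{inv}, $\Pi\Av\nabla_w$ and $\Pi\Av\Delta_w$ depend only on
$W_fwW_f$. So each has the form $\pi_*\cO(\lambda)$, and is perverse.

b) Let $\cF$ be perverse coherent. Choose a finite complex $\cG$ of sheaves
$V\otimes\cO$, and a map $\cG\to\cF$ whose cone has $\cH^i=0$ for $i>-2$. Then
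$\cG$ lies in perverse degrees $\le0$, and $H^0\cG=\cF$. We have
$\Hom(\Phi\pi^*\cG,M)=\Hom(\cG,\Pi M)$. By (a), $\Phi\pi^*\cG$ lies in degrees
$\le0$, and $\cF^\sharp=H^0(\Phi\pi^*\cG)$ satisfies
\[
\Hom(\cF^\sharp,M)=\Hom(\cF,\Pi M)\ \text{ for }M\in\cP_{IW},\qquad
\Pi\cF^\sharp=H^0(\cG\otimes\pi_*\cO).
\]

Suppose that $\cF$ is a nonzero subobject of $\pi_*\cO=\Pi\dpsi$. Then
$\cF^\sharp$ surjects onto the simple object $\dpsi$, so $\Pi\cF^\sharp$
surjects onto $\pi_*\cO$. Hence $\cF$ is nonzero on the regular class. By
self-duality, so is every nonzero quotient of $\pi_*\cO$. Thus $\pi_*\cO$ is
the minimal extension of the structure sheaf of the regular class. The same is
true of $\cO_{\cU}$, which is self-dual and sits in degree $0$.

c) By (b), the unit $\cF\to\Pi\cF^\sharp$ is an isomorphism. Let $L$ be simple
and $0\ne\cF\subset\Pi L$. Then $\cF^\sharp\to L$ is onto, so $\cF=\Pi L$.
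Thus $\Pi L$ is simple or zero. If $\Pi L\cong\Pi L'=\cF\neq0$ with
$L\not\cong L'$, then $\cF^\sharp$ surjects onto $L\oplus L'$, and $\cF$ onto
$\cF\oplus\cF$, which is impossible. Every simple $\cF$ is the image of a
composition factor of $\cF^\sharp$.

It remains to see that $\Pi\Av L_w\ne0$ for $w\in W^f$. Let
$w\in W_ft_\lambda$, and let $m_\nu(V)$ denote weight multiplicities. For
$y\in W_ft_\nu$, the Euler characteristic of
$\Hom^\bu(V\otimes\dpsi,\Av\nabla_y)$ is $m_\nu(V)$, by Facts \ref{central}(c)
and \ref{IW}. No $y<w$ lies in $W_fwW_f$. So the Euler characteristic for
$\Av L_w$ is $m_\lambda(V)$ plus a combination of $m_\nu(V)$ with
$\nu\notin W_f\lambda$. This functional takes the value $1$ on the virtual
character $\sum_{\nu\in W_f\lambda}e^\nu$, so it is nonzero on some $V$.
\end{proof}

\section{Cells and unipotent classes}

\begin{Lem}\label{meets}
Every left cell meets $\fW$. Every two-sided cell meets $W^f$.
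\end{Lem}

\begin{proof}
Suppose that a left cell $\Gamma$ misses $\fW$. Fix $w\in\Gamma$ and a regular
dominant $\lambda$. Each $y\in\Gamma$ has $sy<y$ for some finite $s$, and
$J_\lambda=\nabla_{t_\lambda s}*\nabla_s$. So $J_\lambda*L_y\in D^{\le-1}$. By
induction, constituents from $\Gamma$ occur in $J_{n\lambda}*L_w$ only in
degrees $\le-n$.

But $J_{n\lambda}$ is perverse, and $-*L_w$ has finite amplitude because $L_w$
is built from finitely many shifts of costandard objects. So for large $n$ all
constituents of $J_{n\lambda}*L_w$ lie strictly below $\Gamma$. The same is
then true of $J_{-n\lambda}*J_{n\lambda}*L_w=L_w$, a contradiction.

For the second claim, move within a left cell to $\fW$, and then within a
right cell to $(\fW)^{-1}$. The second move does not leave $\fW$.
\end{proof}

A \emph{positive braid} is a convolution of objects $\nabla_w$.

\begin{Lem}\label{positive}
Let $L_y$ be a constituent of $X\in\cP$, and let $x\le_Ry$. Then $L_x$ is a
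constituent of $H^0(X*b)$ for some positive braid $b$.
\end{Lem}

\begin{proof}
Let $\Omega$ be the set of constituents of all the $H^0(X*b)$. Take
$X'=H^0(X*b)$. By right exactness $H^0(X'*\nabla_s)=H^0(X*b*\nabla_s)$. By
Fact \ref{conv}(b),
\[
[X']+[H^0(X'*\nabla_s)]=[H^{-1}(X'*\nabla_s)]
+\sum_{z:\,zs>z}[X':L_z]\,\bigl(2[L_z]+[L_z*L_s]\bigr),
\]
and all terms are classes of perverse sheaves. So if $L_z\in\Omega$ and
$zs>z$, then the constituents of $L_z*L_s$ lie in $\Omega$. If $zs<z$, the
only constituent is $L_z$. Also $\Omega$ is stable under elements of length
zero. Hence the triangulated subcategory generated by $\Omega$ is a right
ideal.
\end{proof}

Let $Y\subset\cU$ be closed and invariant. An object $X$ is \emph{supported
on $Y$} if, for every finite dimensional invariant $V\subset\cO(\Gc)$
vanishing on $Y$, some iterate $V^{\otimes n}\otimes X\to X$ of $\mu_V$ is
zero. This property passes to cones, to cohomology objects and to
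subquotients. So an object of $D$ or $D_{IW}$ has it if and only if all its
constituents do, and for coherent complexes it has the usual meaning. It is
preserved by $\Phi^{\pm1}$ and by convolution.

On a simple perverse sheaf $\mu_V$ is zero or surjective, so the property then
means that $\mu_V=0$. In that case it is also detected by the exact functor
$\Pi\Av$, provided this functor does not kill the sheaf.

\begin{Thm}\label{cells}
a) For each two-sided cell $c$ there is a unipotent class $O_c$ such that
$L_w$, $w\in c$, is supported on $Y$ exactly when $O_c\subset Y$. The map
$c\mapsto O_c$ is a bijection from two-sided cells to unipotent classes of
$\Gc$, and $c'\le c$ if and only if $O_{c'}\subset\bar O_c$.

b) The functor $\Pi\Av$ matches $c\cap W^f$ with the objects $IC(O_c,\rho)$.
For $w,w'\in c\cap W^f$, the sheaf $L_{w'}$ is a constituent of $V\otimes L_w$
for some $V$.
\end{Thm}

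\begin{proof}
For $w\in W^f$ write $\Pi\Av L_w=IC(O_w,\rho_w)$. By the remarks above, $L_w$
is supported on $Y$ exactly when $O_w\subset Y$. If $x\le_{LR}y$ and $L_y$ is
supported on $Y$, then so is $L_x$. By Lemma \ref{meets} and Proposition
\ref{pcoh}(c), the map $c\mapsto O_c$ is therefore well defined, surjective
and order preserving.

Suppose that $O_w=O_{w'}$. Choose $V$ surjecting onto
$\rho_{w'}\otimes\rho_w^*$. Then $\rho_{w'}$ is a quotient of
$V\otimes\rho_w$, so $IC(O_{w'},\rho_{w'})$ is a constituent of
$V\otimes IC(O_w,\rho_w)$. By Proposition \ref{pcoh}, $L_{w'}$ is a
constituent of $V\otimes L_w$. This gives injectivity and (b).

Let $O'\subset\bar O_w$. The complex $\Kos_{O'}\otimes IC(O_w,\rho_w)$ has
support exactly $\bar O'$, so it has a constituent $IC(O',\rho')$. This
constituent occurs in some $\bigwedge^iV_{O'}\otimes IC(O_w,\rho_w)$. Hence
the cell of $O'$ lies below the cell of $w$.
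\end{proof}

\section{Truncated convolution categories}

From now on we fix a two-sided cell $c$. Put $O=O_c$ and $a=a(O)$, and choose
$u\in O$. By Theorem \ref{cells}, $\Phi$ induces an equivalence
\begin{equation}\label{open}
D^b\Coh^{\Gc}(\pi^{-1}\cU_O)\cong D_{IW}/D_{IW,<c}.
\end{equation}

\subsection{The $a$-function and truncated convolution}

\begin{Prop}\label{bound}
Let $X,Y\in\cP$. If $H^i(X*Y)$ has a constituent from $c$, then $|i|\le a$.
\end{Prop}

\begin{proof}
We first claim that for $M\in D_{IW}^{\le0}$, $Y'\in D^{\le0}$ and any class
$O'$,
\begin{equation}\label{twoa}
\cH^i\Pi(M*Y')\ \text{ vanishes along $O'$ for }\ i>2a(O').
\end{equation}
We may assume that $Y'=\Delta_w$ and, by \eqref{inv}, that $w^{-1}\in\fW$. Let
$\lambda$ be sufficiently dominant. Every wall separating the fundamental
alcove from the dominant alcove of $w^{-1}$ also separates it from the alcove
of $t_\lambda$. So $t_\lambda=w^{-1}x$ with lengths adding, and
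$\Delta_w=\nabla_x*J_{-\lambda}$.

Put $E=\Phi^{-1}(M*\nabla_x)$. For dominant $\nu$, the complex
$\pi_*E(\nu)=\Pi(M*\nabla_x*J_\nu)$ lies in perverse degrees $\le0$. For very
dominant $\nu$, the sheaves $\cH^i(E)(\nu)$ are globally generated and have no
higher cohomology. It follows that $\cH^i(E)$ vanishes over $O'$ for
$i>a(O')$. Since $\Pi(M*\Delta_w)=\pi_*E(-\lambda)$ and the fibers over $O'$
have dimension $a(O')$, we get \eqref{twoa}.

Let $m$ be the top degree in which $X*Y$ has a constituent from a cell $\ge c$.
The cells which are not $\ge c$ span an ideal, and we work modulo this ideal.
By Lemmas \ref{meets} and \ref{positive}, there are positive braids $b',b$
such that $H^m(b'*X*Y*b)$ has a constituent $L_w$, with $w\in W^f$ in a cell
$\ge c$. Restrict $\Pi(\Av(b'*X)*(Y*b))$ to the open union of the classes
whose closure contains $O$. The restriction has nonzero perverse cohomology in
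degree $m$. On this open set $a(O')\le a$, so \eqref{twoa} gives $m\le a$. The
lower bound follows by Verdier duality.
\end{proof}

For $X,Y\in\cP_c$ define the \emph{truncated convolution}
$X\bu Y=H^a(X*Y)\in\cP_c$. By the Proposition, the objects of
$D_{\le c}/D_{<c}$ in degrees $\le-a$ are closed under convolution, and $\bu$
is the induced product on their cohomology in degree $-a$. So $\bu$ is
associative and right exact in each variable. The same formula defines a right
exact action of $\cP_c$ on $\cP_{IW,c}$.

For $M,M'\in D_{IW}$ put $\sR(M,M')=\pi_*R\cH om(\Phi^{-1}M,\Phi^{-1}M')$.
Thus $\Pi=\sR(\dpsi,-)$. The module of sections of $\cH^i\sR(M,M')$ is
$\varinjlim\Hom(M,V\otimes M'[i])$, where $V$ runs over the finite dimensional
submodules of the regular representation. Functions act on it through $\mu$.
Convolution with $Y\in\cP$ commutes with $V\otimes-$ and with $\mu$, so
adjunction gives an isomorphism of $\cO_{\cU}$-modules
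\begin{equation}\label{adj}
\cH^i\sR(\Av Y,M)\cong\cH^i\Pi(M*Y^\vee).
\end{equation}

\begin{Lem}\label{nondeg}
Let $X\in\cP_c$ be nonzero. Then $\Av H^0(b*X)$ is nonzero in $\cP_{IW,c}$ for
some positive braid $b$, and $X\bu L_y\ne0$ for some $y\in c$.
\end{Lem}

\begin{proof}
The first claim follows from Lemmas \ref{meets} and \ref{positive}. Let
$M=\Av L_w$ be a simple quotient of $\Av H^0(b*X)$ in $\cP_{IW,c}$. Then
$M\bu L_y$ is a quotient of $\Av H^0(b*(X\bu L_y))$. So it suffices to show
that $M\bu L_{w^{-1}}\ne0$.

By \eqref{adj}, this follows if $\cH^{2a}\sR(M,M)$ is nonzero at the generic
point of $O$. The complex $\sR(M,M)$ is self-dual and supported on $\bar O$,
and the local ring at this point is Gorenstein of dimension $2a$. So the stalk
of $\cH^{2a}$ is Matlis dual to the stalk of $\cH^0$. The latter contains the
identity of $\Phi^{-1}M$, which is nonzero there by \eqref{open}.
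\end{proof}

\subsection{Monoidal category $\cB_c$}
Let $\cB_c\subset\cP_c$ and $\cM_c\subset\cP_{IW,c}$ be the full subcategories
of objects on which $\mu_{V_O}$ vanishes. They contain all simple objects, and
they are stable under subquotients, under $V\otimes-$ and under $\bu$.

Put $K=F(\pi^*\Kos_O)$. It is represented by the complex
$\cZ(\bigwedge^\bu V_O)$, so it comes with a map $\delta\to K$. Exterior
multiplication is a null-homotopy of $\mu_{V_O}$ on this complex. Hence
$K\in D_{\le c}$, and each $H^i(K)$ defines an object of $\cB_c$.

\begin{Prop}\label{unit}
Modulo $D_{<c}$, the complex $K$ lies in degrees $\le-a$. The object
$\one=H^{-a}(K)$ is a unit of $(\cB_c,\bu)$, and it acts as the identity on
$\cM_c$.
\end{Prop}

\begin{proof}
Let $X$ be perverse. By Fact \ref{central}(a), both $K*X$ and $X*K$ lie in
degrees $\le0$, and their $H^0$ is the cokernel of $\mu_{V_O}$ on $X$.

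Suppose that the top cohomology of $K$ modulo $D_{<c}$ is in degree $m>-a$. By
Lemma \ref{nondeg}, $H^{m+a}(K*L_y)=H^m(K)\bu L_y$ is nonzero for some $y$.
This contradicts the previous paragraph. Now $\delta\to K$ induces
isomorphisms $X\to H^0(K*X)=\one\bu X$ for $X\in\cB_c$, and
$X\to H^0(X*K)=X\bu\one$ for $X$ in $\cB_c$ or $\cM_c$.
\end{proof}

In particular, for a positive braid $b$ and $X\in\cB_c$ we have
\begin{equation}\label{braid}
H^0(b*X)\cong H^0(b*\one)\bu X .
\end{equation}

\subsection{The algebra $A$}\label{algebra}
Let $M,M'\in\cM_c$. The functor $V\mapsto\Hom(V\otimes M,M')$ is represented
by a rational $\Gc$-module, which $\mu$ makes into an equivariant
$\cO(\bar O)$-module. Let $\hh(M,M')$ be its fiber at $u$. This is a
$Z_u$-module. Composition of morphisms and the functors $-\bu X$ induce
equivariant maps on these spaces.

Put $n=\dim\Gc/\Bc$, and fix a regular dominant weight $\nu$. Tilting objects
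generate $D_{IW}$. So we can choose a tilting object $T\in\cP_{IW}$ which has
$\dpsi$ as a summand, and which generates a thick subcategory containing
$\Phi\cO(i\nu)$ for $0\le i\le n$. By Fact \ref{conv}(a), the functor
$T*-:D\to D_{IW}$ is $t$-exact. Put
\[
P=T*\one\in\cM_c,\qquad A=\hh(P,P),\qquad \Theta=\hh(P,-),\qquad
\Psi(X)=\Theta(P\bu X).
\]
Then $\Theta(M)$ is a right $A$-module, and $\Psi(X)$ is an $A$-bimodule. Let
$e\in A$ be the invariant idempotent of the summand $P_0=\Av\one$ of $P$.

\begin{Prop}\label{bimod}
a) The algebra $A$ is finite dimensional, and $\Theta$ is an equivalence from
$\cM_c$ to finite dimensional $Z_u$-equivariant right $A$-modules. We have
$\Theta(V\otimes M)=V\otimes\Theta(M)$, and $\mon$ acts on it through the
action of $u$ on $V$.

b) $\Theta(M)e$ is the fiber of $\cH^a\Pi M$ at $u$, and $eAe=k$.

c) $\Psi$ is an exact faithful monoidal functor from $\cB_c$ to equivariant
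$A$-bimodules, and it commutes with $V\otimes-$.
\end{Prop}

\begin{proof}
a) Let $M\in\cP_{IW,\le c}$. By \eqref{adj}, on $\cU_O$ the complex
$\sR(\Av\Delta_w,M)$ lies in ordinary degrees $\le a$, and
$\sR(\Av\nabla_w,M)$ lies in degrees $\ge a$. So $\sR(T,M)|_{\cU_O}$ is a
sheaf $\cF_M$ placed in degree $a$. The functor $M\mapsto\cF_M$ is exact on
$\cP_{IW,c}$.

It is also faithful. Indeed, $\cO(\nu)$ is pulled back from $\cO(1)$ under a
finite map $\Ut\to\cU\times\mathbb P^n$, and $\cO,\dots,\cO(n)$ generate the
derived category of $\mathbb P^n$. So $\cF_M=0$ forces $\Phi^{-1}M$ to vanish
over $\cU_O$.

Now let $M\in\cM_c$, so that $\cF_M$ is an equivariant vector bundle on $O$.
In the quotient category \eqref{open} we have $\Hom(V\otimes T,M[i])=0$ for
$i<a$, and
\begin{multline*}
\Hom(V\otimes P,M)=\Hom(V\otimes(T*K),M[a])\\
=\Hom(V\otimes T,M[a])=\Hom_{\Gc}(V,\Gamma(O,\cF_M)).
\end{multline*}
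The first equality comes from Proposition \ref{unit}. For the second, filter
$K$ by its terms. The vanishing for $i<a$ leaves the kernel of the map
$\Hom(V\otimes T,M[a])\to\Hom(V\otimes V_O\otimes T,M[a])$ induced by
$\mu_{V_O}$, and this map is zero.

Thus $\Theta(M)$ is the fiber of $\cF_M$ at $u$. It follows that $\Theta$ is
exact and faithful with finite dimensional values, that it has the stated
compatibilities, and that
\[
\Hom(V\otimes P,M)=\Hom_{Z_u}(V,\Theta M)=\Hom_{A,Z_u}(V\otimes A,\Theta M).
\]
Every $Z_u$-module is a quotient of some $V$. Hence every $M$ has a
presentation by objects $V\otimes P$, and every equivariant module has a
presentation by modules $V\otimes A$. So $\Theta$ is an equivalence.

b) The first claim is the above computation for the summand $\dpsi$ of $T$. By
Proposition \ref{pcoh}(b), $\Pi\Av K=\Kos_O$. So on $\cU_O$ we have
$\cH^a\Pi P_0=\cH^0\Kos_O=\cO_O$, and $eAe=k$.

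c) The functor is exact because $P\bu X=T*X$. It commutes with $V\otimes-$ by
(a) and the centrality of $\cZ$. The map
\[
\Theta(M)\otimes_A\Psi(X)\to\Theta(M\bu X),\qquad
f\otimes g\mapsto(f\bu X)\circ g,
\]
is bijective for $M=V\otimes P$. By right exactness it is bijective for all
$M$. Taking $M=P\bu X'$ gives the monoidal structure.

If $\Psi(X)=0$, then $M\bu X=0$ for all $M\in\cM_c$. Take
$M=\Av H^0(b*\one)$. By \eqref{braid} and Lemma \ref{nondeg}, $X=0$.
\end{proof}

\begin{Lem}\label{left}
a) For a left cell $\Gamma\subset c$, the right annihilator of $\Psi(L_x)$ is
the same ideal $\fp_\Gamma$ for all $x\in\Gamma$. It is the annihilator of a
simple equivariant $A$-module.

b) If $x,y\in c$ and $x\le_Ly$, then $x$ and $y$ lie in the same left cell.
\end{Lem}

\begin{proof}
Let $w\in c\cap\fW$. Put $N_w=\Theta(\Av L_w)$, and let $\fp_w$ be its
annihilator. We claim that for every $M\in\cM_c$, the object $M\bu L_w$ is a
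quotient of some $V\otimes\Av L_w$.

Suppose that $z\in c\cap\fW$ has $zs<z$ for a finite $s$. Then
$\Av L_z*L_w=\Av L_z*(\Delta_s*L_w)[1]$, and $\Delta_s*L_w$ is perverse
because $sw>w$. By Proposition \ref{bound}, $\Av L_z\bu L_w=0$. Now a
surjection $V\to\Theta(M)e$ gives a map $V\otimes P_0\to M$. By Proposition
\ref{bimod}(b), all composition factors of its cokernel are such $\Av L_z$.
The claim follows by applying the right exact functor $-\bu L_w$.

Let $x\in c$ and $x\le_Lw$. By Lemma \ref{positive} and \eqref{braid}, $L_x$
is a subquotient of $Y\bu L_w$ for some $Y\in\cB_c$. The claim for $M=P\bu Y$
shows that $\Psi(L_x)\fp_w=0$. Since $\Psi(L_x)\ne0$, Lemma \ref{azumaya}(a)
shows that its right annihilator is exactly $\fp_w$. With Lemma \ref{meets}
this proves (a).

In (b) we may assume that $x,y\in\fW$. We have just shown that $\fp_x=\fp_y$.
By Lemma \ref{azumaya}(a), $N_y$ is a subquotient of $V\otimes N_x$ for some
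$V\in\Rep(\Gc)$. So $L_y$ is a constituent of $\cZ(V)*L_x$, and $y\le_Lx$.
\end{proof}

\section{Main result}

For $d\in c$ define $\Res_d:\Rep(\Gc)\to\cP_c$ by $\Res_d(V)=L_d*\cZ(V)$. As
in \cite{B1}, let $\cA_d\subset\cP_c$ be the full subcategory of subquotients
of the objects $\Res_d(V)$. Recall that $u\in O_c$, that $Z_u$ is its
scheme-theoretic centralizer, and that $\ell$ is arbitrary.

\begin{Thm}\label{main}
a) Every left cell $\Gamma\subset c$ contains a unique element $d$ such that
$L_x\bu L_d\cong L_x$ for all $x\in\Gamma$. It satisfies $d=d^{-1}$.

b) For this $d$, the category $(\cA_d,\bu)$ is monoidal with unit $L_d$. There
are a subgroup scheme $H_d\subset Z_u$ and a monoidal equivalence
$\cA_d\cong\Rep(H_d)$ which takes $\Res_d$ to restriction and $\mon$ to the
action of $u$.

c) The scheme $Z_u/H_d$ is finite. In particular, $H_d$ contains the identity
component of the reduced centralizer of $u$.
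\end{Thm}

We call $d$ the \emph{Duflo involution} of $\Gamma$. In characteristic zero it
is the usual one, by \cite[2.9]{L2}.

\begin{proof}
a) Take $w\in\Gamma$. The map $L_w*K\to H^0(L_w*K)=L_w$ is nonzero in
$D/D_{<c}$. By adjunction it gives a nonzero map $K\to L_{w^{-1}}*L_w$. The
source lies in degrees $\le-a$, and the target in degrees $\ge-a$. So we get a
nonzero map $\one\to H^{-a}(L_{w^{-1}}*L_w)$. Let $L_d$ be a simple quotient
of its image. Then $d\le_Lw$ and $d\le_Rw^{-1}$. By Lemma \ref{left}(b), both
$d$ and $d^{-1}$ lie in $\Gamma$.

The bimodule $\Psi(L_d)$ is a quotient of $\Psi(\one)=A$, and its right
annihilator is $\fp_\Gamma$. Hence
\[
\Psi(L_d)=\bar A:=A/\fp_\Gamma .
\]
For $x\in\Gamma$, the quotient map $\one\to L_d$ induces a map
$L_x\to L_x\bu L_d$. It becomes invertible under $\Psi$, by Lemma
\ref{left}(a), and so it is invertible.

If $d'\in\Gamma$ has the same property, then $L_d\cong L_d\bu L_{d'}$ is a
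quotient of $\one\bu L_{d'}=L_{d'}$. So $d'=d$. Finally, applying $\iota$ to
$L_{d^{-1}}\bu L_d\cong L_{d^{-1}}$ gives $L_{d^{-1}}\bu L_d\cong L_d$. So
$d=d^{-1}$.

b), c) Lemma \ref{azumaya} applies to $\bar A$. Let $C=\cO(Z_u/H)$ be its
center. We have $\Psi(\Res_dV)=V\otimes\bar A$. So $\Psi$ sends $\cA_d$ to
$\bar A$-bimodules on which the two actions of $C$ agree, that is, to
$\Rep(H)$. On these bimodules $\otimes_A$ is biexact, with unit $\bar A$.
Since $\Psi$ is exact, faithful and monoidal, $\bu$ is biexact on
$\cA_d\times\cA_d$, and $\one\to L_d$ makes $L_d$ a unit for it.

By centrality, $\Res_dV\bu\Res_dV'\cong\Res_d(V\otimes V')$. With biexactness
this shows that $\cA_d$ is closed under $\bu$. We now have exact monoidal
functors $\Rep(\Gc)\to\cA_d\to\Rep(H)$ whose composition is restriction. Lemma
\ref{tannaka} gives $\cA_d\cong\Rep(H_d)$ with $H\subset H_d\subset\Gc$.

By Proposition \ref{bimod}(a), $\mon$ becomes the action of $u$. It is a
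morphism in $\cA_d$, so $u$ commutes with $H_d$ in every representation of
$\Gc$. Thus $H_d\subset Z_u$. Since $Z_u/H=\Spec C$ is finite, so is
$Z_u/H_d$.
\end{proof}

\begin{Thm}\label{canonical}
The set $c\cap W^f$ contains exactly one Duflo involution $d^f$.

a) The simple objects of $\cA_{d^f}$ are the $L_w$, $w\in c\cap W^f$.

b) We have $H_{d^f}=Z_u$ as group schemes.
\end{Thm}

\begin{proof}
By Theorem \ref{cells}(b), the set $c\cap W^f$ lies in a single left cell
$\Gamma$. This cell is contained in $(\fW)^{-1}$. Its Duflo involution $d^f$
equals its own inverse, so it lies in $W^f$.

a) Every $L_w$, $w\in c\cap W^f$, lies in $\cA_{d^f}$ by Theorem
\ref{cells}(b). Conversely, let $L_w\in\cA_{d^f}$. By centrality $w\le_Ld^f$
and $w\le_Rd^f$. By Lemma \ref{left}(b), both $w$ and $w^{-1}$ lie in
$\Gamma$. Hence $w\in W^f$.

b) We keep the notations of the previous proof. By Proposition \ref{bimod}(b),
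$e\bar Ae$ is a quotient of $eAe=k$. It is also the fiber at $u$ of
$\cH^a\Pi\Av L_{d^f}$, which is nonzero. So $e\bar Ae=k$, and $z\mapsto ze$ is
a $Z_u$-equivariant algebra homomorphism $C\to k$. Thus $Z_u/H$ has a point
fixed by the group scheme $Z_u$. It follows that $H=Z_u$, and so
$H_{d^f}=Z_u$.
\end{proof}

\begin{Cor}
For every $\ell$ and every unipotent $u\in\Gc(k)$ there is a two-sided cell
$c$, namely the one with $u\in O_c$, such that $\Rep(Z_u)$ is monoidally
equivalent to a full subcategory of $(\cP_c,\bu)$ whose simple objects are the
$L_w$, $w\in c\cap W^f$. The degree $a$ in which convolution is truncated is
the dimension of the Springer fiber of $u$.
\end{Cor}

\begin{proof}
Combine Theorems \ref{cells}, \ref{main} and \ref{canonical} with Fact
\ref{unip}(a).
\end{proof}

\section{Further remarks}

\begin{Rem}
By Theorem \ref{cells}, two-sided cells are counted by the tables of unipotent
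classes in \cite{Sp}. Their number rises from $5$ to $6$ for $G_2$ with
$\ell=3$, from $16$ to $20$ for $F_4$ with $\ell=2$, and from $45$ to $46$ for
$E_7$ with $\ell=2$. For $E_8$ it rises from $70$ to $74$ with $\ell=2$, and
to $71$ with $\ell=3$. So the Corollary also covers the unipotent classes
which have no counterpart in characteristic zero.
\end{Rem}

\begin{Rem}
Two questions are left open. We have not compared the cells for good $\ell$
with the Kazhdan--Lusztig cells as subsets of $W$. Nor have we shown that the
faithful functor $\Psi$ is an equivalence. That would describe the whole
category $\cB_c$, in the spirit of \cite{BO,BL}.
\end{Rem}

\end{document}
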